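\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}{Claim}[thm]
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Zd}{\Z^d}
\newcommand{\Rd}{\R^d}
\renewcommand{\Pr}{\operatorname{\mathbf{Pr}}}
\newcommand{\E}{\operatorname{\mathbf{E}}}
\newcommand{\F}{\mathcal F}
\newcommand{\B}{\mathcal B}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ind}{\mathbf 1}

\title{A Shape Theorem for First-Passage Competition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the long-time geometry of first-passage competition on $\Zd$, $d\ge2$, when the traversal time distributions of the species are unrelated to one another. In this generality the infection times are not subadditive and no species dominates another, and it has not been known whether the infected region has an asymptotic shape. We prove that it does, for two species with arbitrary continuous distributions of finite mean, and for any finite number of species whose distributions have $0$ in their support and satisfy a generic nondegeneracy condition. The limit shape is random and can be nonconvex. In each direction its boundary lies on the boundary of the limit shape of one of the species, and species with any other speed in that direction have density zero there.

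As a consequence we determine, up to a countable set, the speed ratios at which two arbitrary species can coexist. We also extend the planar density theorem of Garet and Marchand to all dimensions and to distributions that are not stochastically ordered.
\end{abstract}

\section{Introduction}

\subsection{Brief Description of the Model}

In first-passage competition, $k\ge2$ species spread through the nearest-neighbor lattice $\Zd$, $d\ge 2$, and a vertex belongs forever to the first species that reaches it. Species $j$ needs time $\tau_j(e)$ to cross the edge $e$. Throughout the paper, the \textbf{traversal times} $\tau_j(e)$ are independent, and the distribution function $F_j$ of $\tau_j(e)$ is \emph{continuous with finite mean}. Only one of the $k$ times on an edge is ever used, so independence between species is just a convenient choice of coupling.

An \textbf{initial configuration} is a finite nonempty set $A\subset\Zd$ with a species assigned to each of its vertices. We write $t(x)$ for the \textbf{infection time} of $x$ and $\sigma(x)$ for the species that takes $x$. Thus $t=0$ on $A$, and for $x\notin A$,
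\begin{equation}\label{dynamics}
t(x)=\min_{y\sim x}\big[t(y)+\tau_{\sigma(y)}(\{y,x\})\big].
\end{equation}
The minimizing neighbor is almost surely unique. It is called the \textbf{parent} of $x$, and it passes its species to $x$. Following parents back to $A$ traces out the \textbf{lineage} of $x$. A species \textbf{survives} if it takes infinitely many vertices, and two species \textbf{coexist} if both survive.

A single species growing alone is first-passage percolation, and it obeys the Shape Theorem of Cox and Durrett \cite{CD} and Kesten \cite{Kes}. There is a norm $\mu_j$, the \textbf{shape function} of species $j$, such that it reaches $x$ at time $\mu_j(x)+o(|x|)$. The unit ball $\B_j$ of $\mu_j$ is its \textbf{limit shape}. We ask what replaces this theorem when the species compete.

\subsection{Earlier Work}

H\"aggstr\"om and Pemantle \cite{HP98} introduced the model with exponential traversal times. Two species with the same distribution can coexist \cite{HP98,GM05,Hof05}. In that case the infected region is simply a first-passage percolation ball, and its division into territories is studied in \cite{Gou,Pim}.

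For unequal exponential rates, H\"aggstr\"om and Pemantle \cite{HP00} showed that if the slower species survives, then the whole infected region grows at the slower speed. They deduced that coexistence is impossible for all but countably many ratios of the rates. Garet and Marchand \cite{GM08} extended these results to stochastically ordered distributions. They also proved that in dimension two the species cannot both have positive density, by a planar argument that does not carry over to $d\ge3$. Recently Amir, Elboim and Kozma \cite{AEK} removed the countable exceptional set for exponential times on $\Z^2$.

All of these results on unequal species begin with a coupling in which $\tau_1\le\tau_2$. It ensures that the infected region contains the ball that the slower species would have infected alone. Blair-Stahn \cite{BS} developed the model for an arbitrary pair of distributions, introduced a deterministic competition process driven by the pair of norms, and showed that a species conquers suitable star-shaped regions in which it is strictly ahead. His results on finite initial configurations, however, again concern exponential times.

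Without an ordering there is a basic obstacle. The species block each other's good paths, so a region in which they are finely mixed might advance more slowly than any of them would alone. The only evident lower bound on the growth comes from charging $\max_j\tau_j(e)$ for every edge. With three or more species, the process also loses its monotonicity in the traversal times.

\subsection{Main Results}

Let $H_j(p)=\max_{v\in\B_j}\ip pv$ be the support function of $\B_j$. We assume that one of the following conditions holds.
\begin{description}
\item[(2S)] There are two species: $k=2$.
\item[(ND)] The support of every $F_j$ contains $0$, and for $i\ne j$ the set $\{p\in\Rd: H_i(p)=H_j(p)\}$ has empty interior.
\end{description}
The names stand for ``two species'' and ``nondegenerate.'' The second half of (ND) is generic. Indeed, only countably many level sets of $H_i/H_j$ can have an interior point. So if each $\tau_j$ is replaced by $\tau_j/\lambda_j$, it holds as soon as the ratios $\lambda_i/\lambda_j$ avoid a countable set.

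\begin{thm}[Shape Theorem for first-passage competition]\label{shape}
Assume {\rm(2S)} or {\rm(ND)}, and fix an initial configuration. Almost surely there is a (random) Lipschitz function $g$ on $\Rd$, positively homogeneous of degree one, such that
\[
g(x)\in\{\mu_1(x),\dots,\mu_k(x)\}\quad\text{for every }x\in\Rd,
\]
and $t(x)=g(x)+o(|x|)$ as $|x|\to\infty$ in $\Zd$. Equivalently, with $\B=\{g\le1\}$, for every $\epsilon>0$ and all large $s$,
\[
(1-\epsilon)s\B\subseteq\{x\in\Rd: t(\lfloor x\rfloor)\le s\}\subseteq(1+\epsilon)s\B .
\]
\end{thm}

The second theorem says who occupies this shape. A species that is slower than $g$ in some direction clearly cannot be found there. The point is that a species that is faster than $g$ cannot be found there either, except on a negligible set.

\begin{thm}[Asymptotic territories]\label{territory}
Under the same assumptions, almost surely, for every $j$ and every $r>0$,
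\[
\operatorname{vol}\big\{x\in[-r,r]^d:\ \sigma(\lfloor nx\rfloor)=j,\ \mu_j(x)\ne g(x)\big\}\longrightarrow0\qquad(n\to\infty).
\]
In particular, if the sets $\{\mu_i=\mu_j\}$, $i\ne j$, have volume zero, then the rescaled territory of species $j$ converges locally in measure to the cone $\{g=\mu_j\}$.
\end{thm}

For two species these theorems give the following phase diagram.

\begin{cor}[Coexistence of two arbitrary species]\label{phase}
Let $k=2$, and let $\lambda_-$ and $\lambda_+$ be the minimum and maximum of $\mu_1/\mu_2$ on $\Rd\setminus\{0\}$. Run the process with traversal times $(\tau_1/\lambda,\tau_2)$.
\begin{enumerate}
\item If $\lambda_-<\lambda<\lambda_+$, so that the limit shapes cross, then from a suitable two-point initial configuration both species have positive lower density with positive probability.
\item If $\lambda\notin[\lambda_-,\lambda_+]$, then almost surely one species has density one in $\Zd$, and $\B$ is its limit shape. If the slower species survives, then it is the one with density one.
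\item For all but countably many $\lambda\notin[\lambda_-,\lambda_+]$, coexistence has probability zero from every initial configuration.
\end{enumerate}
\end{cor}

Parts 2 and 3 free the slow growth, density and countability theorems of \cite{HP00,GM08} from the ordering assumption, and the density theorem from planarity as well. Example~\ref{nonconvex} shows that $\B$ can be nonconvex.

Two questions are left open. We do not remove the countable exceptional set in Part 3, and we do not treat three or more species when (ND) fails.

\subsection{Idea of the Proof and Organization}

We look at the process from a typical vertex of a large box. In the limit we see a stationary configuration whose infection times are asymptotically linear, with some slope $p$. Suppose that a species $j$ present in this configuration has $H_j(p)>1$, meaning that it could outrun the front. Shortening finitely many edges on one of its lineages gives it a head start, and we show that it then stays ahead forever. This puts a permanent bend in the infection times. The modification has a fixed cost, so bends occur at a positive fraction of the vertices, and that contradicts the ergodic theorem.

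It follows that the front is never slower than a species that has positive density in it. Since a species found at $x$ satisfies $\mu_j(x)\le t(x)+o(|x|)$, the ratio $t(ru)/r$ is then asymptotically nonincreasing in $r$. This monotonicity takes the place of subadditivity.

The use of averaged increments of passage times goes back to Garet and Marchand \cite{GM05}, Hoffman \cite{Hof05}, and Damron and Hanson \cite{DH}; Lemma~\ref{slope} follows the last of these. Finite modification arguments are standard in the subject (see e.g.\ \cite{BK}), and the deduction of Part 3 of Corollary~\ref{phase} is the coupling argument of \cite{HP00}.

Section~\ref{basics} collects basic properties of the process, and Section~\ref{typical} constructs the stationary limits. Section~\ref{noslow} contains the modification argument. The two theorems are proved in Section~\ref{proofs}, and the corollary in Section~\ref{coexistence}.

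\subsection{Notation}

We write $|\cdot|$ for the Euclidean norm, $\lfloor x\rfloor$ for the coordinatewise integer part, and $\Lambda_R(z)=z+[-R,R]^d\cap\Zd$, with $\Lambda_R=\Lambda_R(0)$. Put $\tau_\wedge=\min_j\tau_j$ and $\tau_\vee=\max_j\tau_j$. For $*\in\{1,\dots,k,\wedge,\vee\}$, the $\tau_*$-weight $\tau_*(\pi)$ of a path $\pi$ is the sum of $\tau_*$ over its edges. The passage time $T_*(x,y)$ is the least weight of a path from $x$ to $y$, and $\mu_*$ is the corresponding shape function. We fix $M$ such that
\begin{equation}\label{M}
\mu_\wedge(v)\ge2|v|/M\qquad\text{for all }v\in\Rd,
\end{equation}
and we let $a_j$ be the infimum of the support of $F_j$.

We always discard the null set on which some weight vanishes or two different sums of weights agree. Since $T_\wedge$-balls are finite, the process can be constructed one infection at a time.

\section{Basic Properties of the Competition Process}\label{basics}

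From \eqref{dynamics} and the existence of lineages,
\begin{equation}\label{apriori}
|t(x)-t(y)|\le T_\vee(x,y),\qquad t(x)\ge T_{\sigma(x)}(A,x).
\end{equation}

The Shape Theorem \cite{CD,Kes} states that $T_*(0,y)=\mu_*(y)+o(|y|)$ almost surely, with $\mu_*$ a norm, provided that $\Pr(\tau_*=0)<p_c(\Zd)$ and the minimum of $2d$ independent weights has a finite $d$th moment. Both conditions hold for a continuous distribution of finite mean. We need the following standard variant.

\begin{lem}[Shape Theorem with both endpoints free]\label{uniform}
Almost surely, for every $\epsilon>0$ there is $K<\infty$ such that for every $*$ and all $x,y\in\Zd$,
\[
|T_*(x,y)-\mu_*(y-x)|\le\epsilon(|x|+|y|)+K .
\]
\end{lem}

\begin{proof}
Call $z$ good if $|T_*(z,y)-\mu_*(y-z)|\le\frac\epsilon2|y-z|+K_0$ for all $y$. For large $K_0$ this has positive probability. By the ergodic theorem, every $x$ then has a good vertex $z$ with $|z-x|=o(|x|)$. Now use $|T_*(x,y)-T_*(z,y)|\le T_*(z,x)=O(|z-x|+1)$.
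\end{proof}

When comparing two weight configurations $\omega$ and $\omega'$ with the same initial configuration, we use primes for quantities computed in $\omega'$. A vertex $y$ is \textbf{affected} if $(t(y),\sigma(y))\ne(t'(y),\sigma'(y))$.

\begin{lem}[Finite speed of influence]\label{influence}
Suppose that $\omega$ and $\omega'$ agree on every edge with an endpoint outside $V\subseteq\Zd$, and that the two processes agree before time $s$. Then every affected vertex $y$ satisfies
\[
\min\{t(y),t'(y)\}\ge s+T_\wedge(V,y).
\]
The right side is the same in $\omega$ and $\omega'$.
\end{lem}

\begin{proof}
We use induction on $\min\{t(y),t'(y)\}$. The claim is clear for $y\in V$. Let $y\notin V$ be affected, say with $t(y)\le t'(y)$, and let $y^-$ be its parent in $\omega$. If $y^-$ were unaffected, then in $\omega'$ species $\sigma(y)$ would arrive at $y$ at time $t(y)\le t'(y)$. As there are no ties, $y$ would be unaffected. So $y^-$ is affected, and
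\[
t(y)\ge t(y^-)+\tau_\wedge(\{y^-,y\})\ge s+T_\wedge(V,y).\qedhere
\]
\end{proof}

The next lemma is well known; see \cite[Section 2.5.2]{BS}. It is special to two species.

\begin{lem}[Monotonicity]\label{monotone}
Let $k=2$, and obtain $\omega'$ from $\omega$ by decreasing some of the times $\tau_j(e)$ of one species $j$. Then at every time, species $j$ occupies at least as much in $\omega'$ as in $\omega$, and the other species occupies at most as much.
\end{lem}

Let $\F_z$ be the $\sigma$-field generated by the \textbf{history} up to time $t(z)$. This is the list of vertices infected by that time, with their infection times, species and parents. The following lemma replaces the Markov property.

\begin{lem}[Conditioning on the history]\label{history}
Given $\F_z$, the vectors $(\tau_1(e),\dots,\tau_k(e))$ are independent for distinct edges $e$. An edge with no endpoint infected strictly before $t(z)$ keeps its original distribution.
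\end{lem}

\begin{proof}
A history prescribes one coordinate on each edge joining a listed vertex to its parent. On every other edge $\{y,y'\}$ with $t(y)<\min\{t(y'),t(z)\}$, it requires that $\tau_{\sigma(y)}(\{y,y'\})>\min\{t(y'),t(z)\}-t(y)$. These conditions are necessary and sufficient for the history to occur, and each involves a single edge.
\end{proof}

\section{The Process Seen from a Typical Vertex}\label{typical}

A \textbf{pattern} is a triple $\xi=(\tau,b,\sigma)$ consisting of traversal times, a function $b\colon\Zd\to\R$ with $b(0)=0$, and an assignment of species to $\Zd$. Patterns carry the product topology and the shifts
\[
\theta_y(\tau,b,\sigma)=\big(\tau(y+\cdot),\ b(y+\cdot)-b(y),\ \sigma(y+\cdot)\big).
\]
A set of patterns is \textbf{local} if it is Borel and depends only on the restriction to some $\Lambda_R$. The pattern of the process seen from $z$ is
\[
\xi_z=\big(\tau(z+\cdot),\ t(z+\cdot)-t(z),\ \sigma(z+\cdot)\big).
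\]
Let $U\subset\Rd$ be a \textbf{rational box}, meaning a product of nondegenerate compact intervals with rational endpoints. We let $Q_n^U$ be the empirical distribution of the patterns $\xi_z$, $z\in nU\cap\Zd$.

\subsection{From Conditional Probabilities to Frequencies}

A change in the weights near one vertex alters the entire future of the process. The following lemma nevertheless turns a local modification into an almost sure statement about frequencies.

\begin{lem}[Comparison of frequencies]\label{frequency}
Let $E,E'$ be local sets, $x\in\Zd$ and $c>0$. Suppose that for every $z\in\Zd$,
\[
\Pr(\xi_z\in E'\mid\F_{z+x})\ge c\Pr(\xi_z\in E\mid\F_{z+x})\quad\text{a.s.}
\]
Then almost surely $\liminf_n\big[Q_n^U(E')-c\,Q_n^U(E)\big]\ge0$ for every rational box $U$.
\end{lem}

\begin{proof}
We have $\{\xi_z\in E\}=\{\xi_{z+x}\in\theta_xE\}$, and $\theta_xE$ is local. So it suffices to prove that for every local $E$, almost surely
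\begin{equation}\label{lln}
\sum_{z\in nU\cap\Zd}\big[\ind\{\xi_z\in E\}-\Pr(\xi_z\in E\mid\F_z)\big]=o(n^d).
\end{equation}
Say that $E$ depends on $\Lambda_R$, and take $R'>R$. Put $V_z=\Zd\setminus\Lambda_{R'-1}(z)$. Let $G_z$ be the event that $T_\wedge(V_z,\Lambda_R(z))$ exceeds the sum of $\tau_\vee$ over all edges of $\Lambda_R(z)$. This event depends only on the weights in $\Lambda_{R'}(z)$, and $\Pr(G_0)\to1$ as $R'\to\infty$.

Consider two configurations in $G_z$ with the same history up to $t(z)$ and the same weights in $\Lambda_{R'}(z)$. By \eqref{apriori} and Lemma~\ref{influence}, applied with $V=V_z$ and $s=t(z)$, no vertex of $\Lambda_R(z)$ is affected. Hence $Y_z=\ind\{\xi_z\in E\}\ind_{G_z}$ is a function of the history up to $t(z)$ and the weights in $\Lambda_{R'}(z)$.

Put $X_z=Y_z-\E(Y_z\mid\F_z)$. Let $y,z\notin A$ be such that $\Lambda_{R'}(y)$ and $\Lambda_{R'}(z)$ are disjoint. On the event $\{t(y)<t(z)\}\in\F_z$, the variable $X_y$ is a function of $\F_z$ and the weights in $\Lambda_{R'}(y)$. By Lemma~\ref{history}, it is therefore conditionally independent of $X_z$ given $\F_z$. So $\E(X_yX_z;\,t(y)<t(z))=0$, and by symmetry $\E X_yX_z=0$.

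It follows that $\sum_{z\in nU}X_z$ has variance $O(n^d)$. Chebyshev's inequality and the Borel--Cantelli Lemma show that this sum is almost surely $o(n^d)$. The same argument applies to $Y_z=\ind_{G_z}$. Together with the ergodic theorem, it shows that the averages over $nU$ of both $\ind_{G_z^c}$ and $\Pr(G_z^c\mid\F_z)$ converge to $\Pr(G_0^c)$. So the left side of \eqref{lln}, divided by $|nU\cap\Zd|$, is asymptotically at most $2\Pr(G_0^c)$ in absolute value. Let $R'\to\infty$.
\end{proof}

\subsection{Stationary Limits and Their Slopes}

Almost surely, for every rational box $U$, the ergodic theorem shows that the law of $\tau$ under $Q_n^U$ converges to the original product law. By \eqref{apriori}, $|b(y)|$ is bounded by the $\tau_\vee$-weight of a fixed path from $0$ to $y$, which is integrable. Another application of the ergodic theorem shows that $(Q_n^U)$ is tight and that each $b(y)$ is uniformly integrable along this sequence. We call any weak subsequential limit $Q$ a \textbf{stationary limit} of the realization. It has the following properties.
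\begin{description}
\item[(Q1)] $Q$ is shift-invariant, and $\tau$ has the original product law under $Q$.
\item[(Q2)] $Q$-a.s., $|b(x)-b(y)|\le T_\vee(x,y)$ for all $x,y$.
\item[(Q3)] $Q$-a.s., every $y$ has a neighbor $y^-$ with $\sigma(y^-)=\sigma(y)$ and $b(y)-b(y^-)=\tau_{\sigma(y)}(\{y^-,y\})$.
\end{description}
Here (Q2) and (Q3) are intersections of closed local conditions, each satisfied by $\xi_z$ for all but finitely many $z$.

\begin{lem}[Existence of a slope]\label{slope}
Under a stationary limit $Q$ there is a shift-invariant random vector $p\in\Rd$ such that $b(y)=\ip py+o(|y|)$ almost surely, and $\E_Q b(y)=\E_Q\ip py$ for all $y$.
\end{lem}

\begin{proof}
For $w\in\Zd$, Birkhoff's theorem shows that $b(nw)/n$ converges almost surely and in $L^1$. By (Q2) and Lemma~\ref{uniform}, $b(y+nw)-b(nw)=o(n)$ for fixed $y$, so the limit is invariant under all shifts. It therefore equals the conditional expectation of $b(w)$ given the invariant $\sigma$-field. This is additive in $w$, so it has the form $\ip pw$.

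Given $\epsilon>0$, there is a finite set of vectors $w$ such that every large $y$ lies within distance $\epsilon|y|$ of a positive multiple $nw$ of one of them. By (Q2) and Lemma~\ref{uniform}, $|b(y)-b(nw)|=O(\epsilon|y|)$. This gives the asymptotics uniformly in the direction.
\end{proof}

\section{Competition Does Not Slow the Front}\label{noslow}

The following proposition is the heart of the paper.

\begin{prop}[No species lags behind its own speed]\label{key}
Assume {\rm(2S)} or {\rm(ND)}. Almost surely, every stationary limit $Q$ satisfies
\[
H_{\sigma(0)}(p)\le1\qquad Q\text{-a.s.}
\]
\end{prop}

We first describe a pattern in which one species is ready to break away, then show that a finite modification lets it do so, and finally show that such patterns occur if the proposition fails.

\subsection{Two Local Events}

The events depend on the following parameters:
\begin{itemize}
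\item a set of species $S$ and a species $j\in S$;
\item vectors $q\in\mathbb Q^d$ and $w\in\Zd$;
\item a self-avoiding path $\pi$ with $\ell\ge1$ edges from a vertex $x$ to $0$;
\item positive rationals $h,\kappa,\epsilon,\zeta,\delta,m_1,m_2$ and positive integers $K,L_1,D,R$.
\end{itemize}
We call the parameters \textbf{admissible} if $\Lambda_{R-1}$ contains $\pi$ and $\pm Dw$, and
\begin{gather}
h>1,\qquad 2\kappa M\le\min\Big\{1-\frac1h,\ \frac1{2h}\Big\},\label{adm1}\\
\ell\zeta<\delta<1,\qquad \frac{R-1}M-K>Dm_1+2L_1+1.\label{adm2}
\end{gather}
There are countably many admissible choices. For a pattern $(\tau,b,\sigma)$ put $L=-b(x)$, and let $E$ be the set of patterns with the following properties.
\begin{description}
\item[(E1)] \emph{(A lineage with time to spare.)} All vertices of $\pi$ have species $j$, and $b(y)>b(x)+\delta$ for $y\in\pi\setminus\{x\}$. Moreover
\[
\ell a_j+h(8K+4)<L<L_1,\qquad\tau_j(\pi)<L+1,
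\]
$\tau_j(e)>a_j+\zeta$ for every edge of $\pi$, and $\tau_\wedge(e)>\delta$ for every edge meeting $\pi$.
\item[(E2)] \emph{(An escape route.)} There is a path $\Gamma$ in $\Lambda_R$ from $0$ to $Dw$, not necessarily self-avoiding, with the following property. If an initial segment of $\Gamma$ ends at $y$ and has $\tau_j$-weight $s$, then
\[
s<b(y)+K,\qquad s<\frac{\ip qy}h-\epsilon|y|+K,\qquad s<Dm_1 .
\]
\item[(E3)] \emph{(A slow past.)} $b(-Dw)<-Dm_2-L_1$.
\item[(E4)] \emph{(A flat front.)} Every $y\in\Lambda_R$ has $\sigma(y)\in S$ and $b(y)>\ip qy-\kappa|y|-K$. Every path in $\Lambda_R$ from $0$ to $y$ has $\tau_\wedge$-weight greater than $|y|/M-K$.
\item[(E5)] \emph{(Slow rivals; imposed only if $k\ge3$.)} For $i\in S\setminus\{j\}$, every path in $\Lambda_R$ from $y'$ to $y$ has $\tau_i$-weight greater than $\ip q{y-y'}/h-\epsilon|y|-\kappa|y'|-K$.
\end{description}
The second event describes a bend in the infection times:
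\[
E'=\{b(Dw)\le Dm_1,\ b(-Dw)\le-Dm_2\}.
\]
Both sets are local, $E$ is open, and $E'$ is closed.

\subsection{Breaking Away}

\begin{lem}[A head start produces a bend]\label{modify}
Assume {\rm(2S)} or {\rm(ND)}. For admissible parameters and every $z\in\Zd$,
\[
\Pr(\xi_z\in E'\mid\F_{z+x})\ge F_j(a_j+\zeta)^\ell\,\Pr(\xi_z\in E\mid\F_{z+x})\quad\text{a.s.}
\]
\end{lem}

The constant is positive and does not depend on $D$ or $R$.

\begin{proof}
Translate space so that $z=0$. Obtain $\omega'$ from $\omega$ by replacing the $\ell$ times $\tau_j(e)$, $e\in\pi$, by independent copies. Consider the $\F_x$-event that no vertex of $\pi$ is infected before $t(x)$; by (E1) it contains $\{\xi_0\in E\}$. On this event the two configurations have the same history up to $t(x)$, and by Lemma~\ref{history} they have the same conditional law given $\F_x$. It therefore suffices to show that if $\xi_0\in E$ and all the new times are at most $a_j+\zeta$, then $\xi_0'\in E'$.

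Assume this from now on. By (E1), the modification only decreases weights. We measure time in both processes from the original infection time of $0$, so that $t=b$ and $t(x)=t'(x)=-L$.

\begin{claim}\label{start}
In $\omega'$, species $j$ takes every vertex of $\pi$. Consequently $t'(0)\le-L+\ell a_j+1$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{start}]
The second statement follows from the first because $\ell\zeta<1$. If $k=2$, the first follows from Lemma~\ref{monotone}.

Let $k\ge3$, so that (ND) holds and $a_j=0$, and suppose the claim fails. The first vertex along $\pi$ that species $j$ loses is infected by time $-L+\ell\zeta<-L+\delta$. So the lost vertex $y\in\pi$ with the smallest $t'(y)$ has $t'(y)<-L+\delta$. Its parent $y^-$ in $\omega'$ is earlier and is not of species $j$, so $y^-\notin\pi$. If $y^-$ were affected, Lemma~\ref{influence} with $V=\pi$ and (E1) would give $t'(y^-)\ge-L+\delta$, which is too late. Thus $y^-$ is unaffected, and \eqref{dynamics} gives $t(y)\le t'(y)<-L+\delta$. Since $y\ne x$, this contradicts (E1).
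\end{proof}

\begin{claim}\label{run}
In $\omega'$, species $j$ takes every vertex of $\Gamma$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{run}]
Suppose not. Let $y$ be the first vertex of $\Gamma$ with $i=\sigma'(y)\ne j$, and let $s$ be the original $\tau_j$-weight of $\Gamma$ up to $y$. By Claim~\ref{start},
\begin{equation}\label{early}
t'(y)\le-L+\ell a_j+1+s .
\end{equation}
By (E1) and the first inequality in (E2), the right side is less than $b(y)$. So $t'(y)<t(y)$, and in particular $y$ is affected. If $k=2$, this contradicts Lemma~\ref{monotone}, and we are done.

Now let $k\ge3$, so again $a_j=0$. The modification may well have helped species $i$, and we must show that it cannot have helped enough. Follow the lineage of $y$ in $\omega'$ backward to the first unaffected vertex $y_0$. One exists because the vertices of $A$ are unaffected. Let $y_1$ be the vertex following $y_0$ on the way to $y$, and put $u=t'(y_1)$.

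Every vertex $v$ of the lineage from $y_1$ to $y$ is affected. So Lemma~\ref{influence} and (E1) give $t'(v)\ge-L$ and
\begin{equation}\label{cone}
T_\wedge(0,v)\le\tau_j(\pi)+T_\wedge(\pi,v)<t'(v)+2L+1 .
\end{equation}
By \eqref{early} and (E2) we have $t'(v)<Dm_1$. By (E4) and \eqref{adm2}, a path from $0$ of $\tau_\wedge$-weight at most $Dm_1+2L_1+1$ stays in $\Lambda_{R-1}$. So these vertices $v$ lie in $\Lambda_{R-1}$, as do optimal $\tau_\wedge$-paths from $0$ to them. In particular $y_0\in\Lambda_R$, whence $i=\sigma(y_0)\in S$.

We now have three inequalities:
\begin{align*}
|y_1|&\le M(u+2L+1+K),\\
u&\ge b(y_1)>\ip q{y_1}-\kappa|y_1|-K,\\
t'(y)&>u+\ip q{y-y_1}/h-\epsilon|y|-\kappa|y_1|-K .
\end{align*}
The first follows from \eqref{cone} and (E4). The second holds by (E4), since $y_0$ is unaffected and $\tau_i$ is unchanged, so that $t(y_1)\le t'(y_1)$. The third is (E5), applied to the lineage from $y_1$ to $y$.

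Use the second inequality to eliminate $\ip q{y_1}$ from the third. Then apply (E2) and the first inequality. With $\beta=2\kappa M$ we get
\begin{align*}
t'(y)&>\frac{\ip qy}h-\epsilon|y|+\Big(1-\frac1h\Big)u-2\kappa|y_1|-2K\\
&>s+\Big(1-\frac1h-\beta\Big)u-2\beta L-4K-1 .
\end{align*}
By \eqref{adm1} the coefficient of $u$ is nonnegative, and $u\ge-L$. Therefore
\[
t'(y)>s-L+\Big(\frac1h-\beta\Big)L-4K-1\ge s-L+\frac L{2h}-4K-1>s-L+1,
\]
where the last step uses (E1). This contradicts \eqref{early}.
\end{proof}

By Claim~\ref{run} and (E2), $t'(Dw)-t'(0)\le Dm_1$. By (E3), the vertex $-Dw$ is infected before time $-L$, so it is unaffected. Since $t'(0)\ge-L$, we obtain
\[
t'(-Dw)-t'(0)\le b(-Dw)+L\le-Dm_2 .
\]
Hence $\xi_0'\in E'$.
\end{proof}

\subsection{Proof of Proposition~\ref{key}}

We work on the almost sure event on which the conclusion of Lemma~\ref{frequency} holds for every admissible choice of parameters, with $c=F_j(a_j+\zeta)^\ell$. Since $E$ is open and $E'$ is closed, every stationary limit $Q$ then satisfies
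\begin{equation}\label{compare}
Q(E')\ge F_j(a_j+\zeta)^\ell\,Q(E).
\end{equation}
Suppose that $Q(H_{\sigma(0)}(p)>1)>0$ for some stationary limit $Q$. We choose the parameters in four steps and contradict \eqref{compare}.

\medskip\noindent\emph{Step 1: The species.} Let $S(\xi)$ be the set of species that appear in the pattern $\xi$. Consider a pattern with $H^*=\max_{i\in S(\xi)}H_i(p)>1$, and choose a rational $\kappa>0$ with $2\kappa M<\min\{1-1/H^*,1/(2H^*)\}$. Take a rational vector $q$ with $|p-q|<\kappa$. If $k\ge3$, then by (ND) we can take $q$ arbitrarily close to $p$ with the numbers $H_i(q)$ all distinct. Let $j$ maximize $H_i(q)$ over $i\in S(\xi)$. If $q$ is close enough to $p$, and the rational $h$ is slightly less than $H_j(q)$, then \eqref{adm1} holds and
\begin{equation}\label{top}
H_j(q)>h,\qquad\text{and, if $k\ge3$,}\quad H_i(q)<h\ \text{ for }i\in S(\xi)\setminus\{j\}.
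\end{equation}
There are countably many possible choices. So we can fix $S,j,q,h,\kappa$, satisfying \eqref{adm1} and \eqref{top} with $S$ in place of $S(\xi)$, such that the event $\{S(\xi)=S,\ |p-q|<\kappa\}$ has positive probability. This event is shift-invariant and $j\in S$. Hence
\[
\mathcal E=\{S(\xi)=S,\ |p-q|<\kappa,\ \sigma(0)=j\}
\]
has positive $Q$-probability as well.

\medskip\noindent\emph{Step 2: The escape route.} Since $H_j(q)>h$, there is $v\in\Zd$ with $\mu_j(v)<\ip qv/h$. A large multiple $w$ of $v$ satisfies
\[
m:=\E T_j(0,w)<\ip qw/h .
\]
Choose a rational $\epsilon\in(0,\kappa)$ with $m<\ip qw/h-\epsilon|w|$. By subadditivity and \eqref{M}, $m\ge\mu_j(w)\ge2|w|/M$. So \eqref{adm1} gives $\ip qw-\kappa|w|>(h-\kappa M/2)m>m$. Choose rationals with
\[
m<m_1<m_2<\ip qw-\kappa|w| .
\]
On $\mathcal E$ we then have $\ip pw>m_2$.

Let $\Gamma_\infty$ be the concatenation of the $\tau_j$-geodesics from $nw$ to $(n+1)w$, $n\ge0$. Consider an initial segment that ends at a vertex $y$ of the $n$th geodesic. By the ergodic theorem its weight is $nm+o(n)$, and the weight of the $n$th geodesic is $o(n)$. So Lemma~\ref{uniform} gives $y=nw+o(n)$, and Lemma~\ref{slope} gives $b(y)=n\ip pw+o(n)$. Thus, almost surely on $\mathcal E$, the first two inequalities of (E2) hold along all of $\Gamma_\infty$ once $K$ is large enough.

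Likewise, (E4) holds on all of $\Zd$ for large $K$, by Lemma~\ref{slope}, Lemma~\ref{uniform} and \eqref{M}. If $k\ge3$, then so does (E5), by Lemma~\ref{uniform}, because \eqref{top} implies $\mu_i\ge\ip q\cdot/h$ for $i\in S\setminus\{j\}$. Fix $K$ such that all these inequalities hold on a subset of $\mathcal E$ of positive probability.

\medskip\noindent\emph{Step 3: The lineage.} By (Q3), on $\mathcal E$ there is an infinite path of species $j$ going backward from $0$, along which $b$ decreases by $\tau_j(e)$ across each edge $e$. It is self-avoiding because the weights are positive. For small $\zeta_0>0$, the edges with $\tau_j(e)\le a_j+\zeta_0$ do not percolate, since $F_j$ is continuous. So the sum of $\tau_j(e)-a_j$ along this path is infinite.

A long enough piece $\pi$ of the path therefore satisfies (E1) and $\ell\zeta<\delta<1$, provided that $L_1$ is large, $\delta$ is small, and $\zeta$ is smaller still. Once more there are countably many choices. So we can fix $\pi,L_1,\delta,\zeta$ such that (E1) and the inequalities of Step 2 hold together on a subset of $\mathcal E$ of probability $\alpha>0$.

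\medskip\noindent\emph{Step 4: The contradiction.} Almost surely on $\mathcal E$, for all large $D$, condition (E3) holds and the part of $\Gamma_\infty$ up to $Dw$ has weight less than $Dm_1$. Hence for every large $D$ we can choose $R$ so large that the parameters are admissible and $Q(E)\ge\alpha/2$. By \eqref{compare},
\[
Q\big(b(Dw)\le Dm_1,\ b(-Dw)\le-Dm_2\big)\ge F_j(a_j+\zeta)^\ell\,\alpha/2
\]
for all large $D$. But $m_1<m_2$, while $b(Dw)/D$ and $-b(-Dw)/D$ both converge to $\ip pw$. So the left side tends to $0$. This contradiction proves the proposition.\qed

\section{The Limit Shape and the Territories}\label{proofs}

Fix a realization for which Lemma~\ref{uniform} and Proposition~\ref{key} hold, as well as the convergence statements of Section~\ref{typical}. The rest of the argument is deterministic. Define
\[
t_n(x)=\frac{t(\lfloor nx\rfloor)}n,\qquad\rho_{j,n}(x)=\ind\{\sigma(\lfloor nx\rfloor)=j\}\qquad(x\in\Rd).
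\]
By \eqref{apriori} and Lemma~\ref{uniform},
\begin{equation}\label{lipschitz}
|t_n(x)-t_n(y)|\le\mu_\vee(x-y)+o(1)
\end{equation}
uniformly on bounded sets. So every sequence $n\to\infty$ has a subsequence along which $t_n$ converges locally uniformly to a Lipschitz function $f$, and each $\rho_{j,n}$ converges weak-$*$ in $L^\infty$ to a function $\rho_j\ge0$, with $\sum_j\rho_j=1$. We call $(f,\rho)$ a \textbf{scaling limit}.

\begin{lem}[Two inequalities for scaling limits]\label{macro}
Let $(f,\rho)$ be a scaling limit.
\begin{enumerate}
\item If $f(x)<\mu_j(x)$, then $\rho_j=0$ almost everywhere in a neighborhood of $x$.
\item For almost every $x$ and every $v\in\Rd$, we have $\ip{\nabla f(x)}v\le\sum_j\rho_j(x)\mu_j(v)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part 1 follows from \eqref{apriori}, since $t(y)\ge\mu_{\sigma(y)}(y)-o(|y|)$.

For Part 2, fix a rational box $U$ and pass to a further subsequence along which $Q_n^U$ converges to some $Q$. Then $Q(\sigma(0)=j)$ is the mean of $\rho_j$ over $U$. For a coordinate vector $e$, the sum of $t(z+e)-t(z)$ over $z\in nU\cap\Zd$ telescopes to a difference of sums over two opposite faces. Hence its average converges to the mean of $\ip{\nabla f}e$ over $U$. By uniform integrability and Lemma~\ref{slope}, the same average converges to $\E_Q\ip pe$. Thus $\E_Qp$ is the mean of $\nabla f$ over $U$.

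Proposition~\ref{key} says that $\ip pv\le\mu_{\sigma(0)}(v)$ for all $v$, $Q$-a.s. Taking expectations gives
\[
\int_U\ip{\nabla f}v\le\int_U\sum_j\rho_j\,\mu_j(v).
\]
Now apply the Lebesgue differentiation theorem to $\nabla f$ and $\rho$.
\end{proof}

\begin{lem}[Radial monotonicity]\label{radial}
Let $(f,\rho)$ be a scaling limit, and let $u\ne0$. Then $\varphi(r)=f(ru)/r$ is nonincreasing on $(0,\infty)$. If $\varphi$ is constant on an interval, then its value there is one of $\mu_1(u),\dots,\mu_k(u)$.
\end{lem}

\begin{proof}
Fix $r$, and let $J=\{j:\mu_j(u)\le\varphi(r)\}$. By Part 1 of Lemma~\ref{macro}, $\rho_j$ vanishes near $ru$ for $j\notin J$. In particular $J$ is nonempty; put $\bar\mu=\max_{j\in J}\mu_j(u)$. By Part 2, $\ip{\nabla f}u\le\bar\mu$ almost everywhere near $ru$. Since $f$ is Lipschitz, it follows that $f((r+s)u)\le f(ru)+s\bar\mu$ for small $s>0$. So the upper right derivative of $\varphi$ at $r$ is at most $(\bar\mu-\varphi(r))/r$. This quantity is nonpositive, and it is negative unless $\varphi(r)$ is one of the numbers $\mu_j(u)$.
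\end{proof}

\begin{proof}[Proof of Theorem~\ref{shape}]
Fix $u\ne0$ and put $\psi(r)=t(\lfloor ru\rfloor)/r$. By \eqref{lipschitz}, $\psi$ is bounded as $r\to\infty$ and its jumps tend to $0$. Suppose that $\psi$ does not converge. Choose
\[
\liminf\psi<c<c'<\limsup\psi\qquad\text{with }c\notin\{\mu_1(u),\dots,\mu_k(u)\}.
\]
By considering upcrossings, we find $r_i<r_i'$ with $r_i\to\infty$ such that $\psi(r_i)\to c$, $\psi\ge c$ on $(r_i,r_i']$, and $\psi(r_i')\ge c'$. Pass to a subsequence along which $r_i'/r_i$ converges to some $r^*\in[1,\infty]$ and $n=\lfloor r_i\rfloor$ gives a scaling limit $(f,\rho)$.

The function $\varphi(r)=f(ru)/r$ has $\varphi(1)=c$ and $\varphi\ge c$ on $[1,r^*)$. If $r^*<\infty$, then $\varphi(r^*)\ge c'$, contradicting the monotonicity in Lemma~\ref{radial}. If $r^*=\infty$, then monotonicity forces $\varphi=c$ on $[1,\infty)$, contradicting the second statement of that lemma.

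Thus $g(u)=\lim_{r\to\infty}\psi(r)$ exists for every $u\neq0$, and we set $g(0)=0$. The function $g$ is positively homogeneous. By \eqref{lipschitz} it is Lipschitz and $t_n\to g$ locally uniformly, which means that $t(x)=g(x)+o(|x|)$. Finally, Lemma~\ref{radial} applied to $f=g$ shows that $g(u)$ is one of the numbers $\mu_j(u)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{territory}]
Every scaling limit now has the form $(g,\rho)$. By homogeneity, $\ip{\nabla g(x)}x=g(x)$ almost everywhere. Taking $v=x$ in Part 2 of Lemma~\ref{macro} gives
\[
\sum_j\rho_j(x)\big[\mu_j(x)-g(x)\big]\ge0\qquad\text{for a.e.\ }x.
\]
By Part 1, each term is nonpositive almost everywhere. So each term vanishes, that is, $\rho_j=0$ almost everywhere on $\{\mu_j\ne g\}$. As this holds for every subsequential limit, the integral of $\rho_{j,n}$ over $[-r,r]^d\cap\{\mu_j\ne g\}$ tends to $0$. The last statement of the theorem follows because $\sum_j\rho_{j,n}=1$.
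\end{proof}

\section{Coexistence of Two Species}\label{coexistence}

\begin{proof}[Proof of Corollary~\ref{phase}]
\emph{Part 1.} Absorb $\lambda$ into $\tau_1$. There are $u_1,u_2$ with $\mu_j(u_j)=1<\mu_{3-j}(u_j)$. Start species $j$ from $\lfloor Nu_j\rfloor$. Fix a small $\gamma>0$, and apply Lemma~\ref{uniform} with $\epsilon=\gamma^2$. With probability tending to $1$ as $N\to\infty$, it holds with $K\le\gamma^2N$. We work on this event, with $N$ large, and write $C$ for constants independent of $\gamma$ and $N$.

Put $r_i=N(1+\gamma)^i$, and concatenate the $\tau_j$-geodesics from $\lfloor r_iu_j\rfloor$ to $\lfloor r_{i+1}u_j\rfloor$, $i\ge0$. The $i$th geodesic has weight at most $(\gamma+C\gamma^2)r_i$. So each of its vertices $y$ lies within distance $C\gamma r_i$ of $r_iu_j$, and the concatenation reaches $y$ with weight at most $r_i-N+C\gamma r_i$. On the other hand,
\[
T_{3-j}(\lfloor Nu_{3-j}\rfloor,y)\ge\mu_{3-j}(y)-N-C\gamma r_i\ge r_i\,\mu_{3-j}(u_j)-N-C\gamma r_i .
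\]
For small $\gamma$ the rival is therefore too late at every vertex, and species $j$ takes the whole path. Hence $g(u_j)\le1+C\gamma<\mu_{3-j}(u_j)$, which forces $g(u_j)=\mu_j(u_j)$. By continuity, $g\ne\mu_{3-j}$ on an open cone around $u_j$. By Theorem~\ref{territory}, species $j$ has full density in this cone. This applies to both species at once.

\emph{Part 2.} Say $\lambda>\lambda_+$, so that $\mu_1/\lambda<\mu_2$ away from $0$; the other case is symmetric. Since $g$ is continuous and $\Rd\setminus\{0\}$ is connected, either $g\equiv\mu_1/\lambda$ or $g\equiv\mu_2$. By Theorem~\ref{territory}, the corresponding species has density one. If species 2 survives, then \eqref{apriori} gives $t(y)\ge\mu_2(y)-o(|y|)$ for infinitely many $y$, so $g\equiv\mu_2$.

\emph{Part 3.} Fix an initial configuration, and run the processes for all $\lambda$ with the same $(\tau_1,\tau_2)$. Let $\lambda_+<\lambda<\lambda'$, and suppose that species 1 survives at $\lambda$. Then it has an infinite line of descent $y_1,y_2,\dots$. By Lemma~\ref{monotone}, it takes these vertices at $\lambda'$ as well, so
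\[
t^{\lambda'}(y_i)\le\frac\lambda{\lambda'}\,t^\lambda(y_i)\le\frac\lambda{\lambda'}\,\mu_2(y_i)+o(|y_i|).
\]
Hence the limit function at $\lambda'$ is not $\mu_2$, and by Part 2, species 2 dies out at $\lambda'$.

So the coexistence events for distinct $\lambda>\lambda_+$ are almost surely disjoint, and only countably many of them can have positive probability. The range $\lambda<\lambda_-$ is handled by exchanging the species and rescaling time. Finally, there are only countably many initial configurations.
\end{proof}

\begin{example}[A nonconvex limit shape]\label{nonconvex}
Let $d=2$. Let $X\in\{1,2\}$ be nonconstant, with $\Pr(X=1)$ above the critical value for oriented bond percolation. Its shape function satisfies $\mu^X(1,1)=2$ by \cite{DL} and $\mu^X(1,0)>1$ by \cite{Mar}. Choose $c$ with $1<c<\mu^X(1,0)$. Give the two species the traversal times $X+\delta Y$ and $c+\delta Y$, where $Y$ is uniform on $[0,1]$ and independent of $X$. Then $\mu_1$ and $\mu_2$ are within a factor $1+\delta$ of $\mu^X$ and $c\|\cdot\|_1$, respectively.

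For small $\delta$, species 1 is thus faster along the diagonal and species 2 is faster along the axis. The proof of Part 1 above gives an initial configuration from which, with high probability, $\B$ contains both $(1,1)/\mu_1(1,1)$ and $(1,0)/\mu_2(1,0)$. When $\delta=0$ these points are $(\frac12,\frac12)$ and $(\frac1c,0)$, and the interior points of the segment joining them that are close to $(\frac1c,0)$ lie outside $\B_1\cup\B_2$. The segment still leaves $\B_1\cup\B_2$ for small $\delta>0$. Since $\B\subseteq\B_1\cup\B_2$, the limit shape is not convex.
\end{example}

\end{document}
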